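\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\title[Klt varieties with semipositive anticanonical bundle]{A Bochner principle for plurisubharmonic functions and klt varieties with semipositive anticanonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\hol}{\mathfrak{hol}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alb}{Alb}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\par\nopagebreak\noindent}
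\newcommand{\strategy}{\noindent\emph{Strategy of the proof}\par\nopagebreak\noindent}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We give a short proof of Dailly's structure theorem for klt projective varieties with semipositive anticanonical bundle, and of the accompanying results on symmetric tensors, holonomy and fundamental groups. It rests on one observation: on a Hermitian bundle with semipositive mean curvature, a plurisubharmonic function of logarithmic growth is invariant under parallel transport. The structure theorem is obtained without the theorem of Matsumura and Wang, the flatness criterion of H\"oring and Peternell, or the singular Beauville--Bogomolov decomposition, which is recovered as a special case.
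\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

On a compact K\"ahler manifold with semipositive Ricci curvature, holomorphic covariant tensors are parallel and the universal cover splits according to the holonomy. From these facts Kobayashi \cite{Kob80} derived a bound on the number of symmetric differentials, and Campana, Demailly and Peternell \cite{CDP14} derived a structure theorem extending the Beauville--Bogomolov decomposition.

On a singular variety the metric is smooth only on the regular locus, where it is incomplete, so the splitting theorems of de Rham and Cheeger--Gromoll do not apply. For $K_X\equiv0$ a decomposition was nevertheless obtained in \cite{Dru18,GGK19,HP19}. The semipositive case is due to Dailly \cite{Dai26}, who builds on that decomposition and on the structure theorem of Matsumura and Wang \cite{MW21}. We reprove Dailly's five theorems without using either. The main one is Theorem~\ref{D}.

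Let $X$ be a complex projective klt variety. Semipositivity of $-K_X$ means that it has a smooth Hermitian metric with curvature $\alpha\geq0$, and seminegativity is defined likewise. Every K\"ahler class then contains a singular K\"ahler metric $\omega$ with $\Ric\omega=\alpha$, see Section~\ref{setup}. Let $k$ be the dimension of the space of tangent vectors fixed by the restricted holonomy group of $(X_\reg,\omega)$.

\begin{theoalph}\label{A}
If $-K_X$ is semipositive, then $h^0(X,\Sym^{[m]}\Omega_X^{[1]})\leq\binom{m+k-1}{m}$ for all $m\geq1$. If $-K_X$ is seminegative, the same bound holds for $h^0(X,\Sym^{[m]}\mathcal T_X)$.
\end{theoalph}

\strategy
A symmetric differential $\sigma$ is a function on the total space of the tangent bundle, and $\log|\sigma-c|$ is plurisubharmonic (psh) for every constant $c$. We show that \emph{every} psh function of logarithmic growth is invariant under parallel transport (Proposition~\ref{bochner}). The reason is that its averages over balls in the fibres are subharmonic on $X_\reg$, where a Liouville theorem holds. Thus $\sigma$ is parallel, and the rest is linear algebra.

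\medskip
The augmented irregularity $\widetilde q(X)$ is the supremum of $h^0(X',\Omega^{[1]}_{X'})$ over all finite quasi-\'etale covers $X'\to X$.

\begin{theoalph}\label{B}
If $-K_X$ is semipositive, then $k=\widetilde q(X)$.
\end{theoalph}

\strategy
Let $F\subset T_{X_\reg}$ be a parallel subbundle with no flat factor. If $F^*$ were pseudo-effective, we would get a psh function on $F$. This function would be invariant under parallel transport, and the curvature of $F$ would vanish at its maxima on the unit spheres. The holonomy forbids this, so $F$ has algebraic leaves. In particular, the leaves orthogonal to the flat factor are algebraic. This forces the monodromy of the flat factor to be a crystallographic group, and Bieberbach's theorem produces the Albanese map.

\begin{theoalph}\label{C}
If $\Ric\omega\geq0$, the holonomy group of $(X_\reg,\omega)$ is compact.
\end{theoalph}

We will read this off from the next theorem. The three kinds of factors are recalled in Definition~\ref{pieces}.

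\begin{theoalph}\label{D}
If $-K_X$ is semipositive, then $X$ has a finite quasi-\'etale cover whose Albanese map is a locally constant fibration, with fibre a product of irreducible Calabi--Yau, irreducible holomorphic symplectic and hereditarily rationally connected varieties. Each factor has irreducible restricted holonomy.
\end{theoalph}

\strategy
All holonomy foliations of the Albanese fibre have algebraic leaves, by the argument above. Hence a cover of the fibre is a product, by \cite{DGP24}. Up to finite index, the monodromy consists of flows of commuting vector fields. These lift to any quasi-\'etale cover of the fibre, so that cover extends to one of $X$.

\begin{theoalph}\label{E}
If $-K_X$ is semipositive, then $\pi_1(X_\reg)$ is virtually abelian.
\end{theoalph}

In \cite{Dai26}, Theorems~\ref{D} and~\ref{E} are stated for canonical singularities. Here klt singularities suffice.

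Besides classical facts, Theorems~\ref{A}--\ref{D} use five quoted results, each stated where it is needed:
\begin{itemize}
\item the construction of $\omega$ and its second-order estimate \cite{EGZ09,BBEGZ19};
\item the algebraicity criterion \cite[Prop.~8.4]{Dru18};
\item the existence of maximally quasi-\'etale covers \cite{GKP16};
\item the splitting theorem for algebraic foliations \cite{DGP24};
\item the pseudo-effectivity of the canonical class of the rational quotient \cite{GHS03,BDPP13}.
\end{itemize}
All five already enter the proof in \cite{Dai26}, directly or through the results cited there. Along with \cite{MW21} and the singular Beauville--Bogomolov theorem, we dispense with the criterion of \cite{HP19}, second Chern classes, polystability of symmetric powers, the Bogomolov--McQuillan theorem, and metric completions and their isometry groups. For Theorem~\ref{E} we follow Dailly in using \cite{FGSW26} and \cite{JLR25}.

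Several ideas come from earlier work. The route from holonomy to non-pseudo-effectivity, algebraic leaves and a product is that of \cite{Dru18,GGK19,HP19}. Bochner principles for tensors on klt varieties were proved in \cite{GGK19,CGGN22,Dai26} by approximating the metric, and our test function $\log(1+e^u)$ imitates the one in \cite{CGGN22}. The closest precedent we know for Proposition~\ref{bochner} is \cite{CCP19}. There, on a smooth variety, certain loci attached to a positive current on a projectivized bundle are shown to be invariant under a flat connection. Bieberbach's theorem is used as in \cite{CG71}, and parallel vector fields are integrated on singular spaces in \cite{FGSW26} as well. The last step of Theorem~\ref{A} is essentially Kobayashi's, and the criterion for rational connectedness is that of \cite{CDP14}.

\section{Bochner principle}

\subsection{Setup and notation}\label{setup}
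Let $X$ be a projective klt variety of dimension $n$, and $H$ an ample line bundle on it. A \emph{cover} is always a finite quasi-\'etale cover. Covers are klt and correspond to the finite-index subgroups of $\pi_1(X_\reg)$. We write $T$ and $\Omega$ for the tangent and cotangent bundles of $X_\reg$. By normality, reflexive tensors on $X$ are the same as holomorphic tensors on $X_\reg$, and they are algebraic. We set $\ddc=i\partial\bar\partial$, and $C$ denotes a constant that may change from line to line.

We call $\omega$ \emph{admissible} if it is a closed positive current with bounded potentials in a K\"ahler class of $X$, which on $X_\reg$ is a K\"ahler metric whose Ricci form is the curvature $\alpha$ of a smooth metric on $-K_X$. Pluriharmonic functions on $X_\reg$ are constant, so the last condition says that $\omega^n$ is proportional to the volume form defined by that metric. For a given class and a given $\alpha$, this Monge--Amp\`ere equation has a unique solution with bounded potentials, and the solution is smooth on $X_\reg$ \cite[Thm.~6.3]{EGZ09}, \cite[Thm.~B.1]{BBEGZ19}. From now on $\omega$ is admissible. Admissibility and the sign of $\alpha$ are inherited in two situations.
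\begin{itemize}
\item They pass to covers. Indeed, finite pullbacks of K\"ahler classes are K\"ahler, and the pullback of $\omega$ solves the pulled-back equation.
\item They pass to a subvariety $W$ near which $X$ is holomorphically and isometrically the product of $W$ and a manifold. Indeed, $W$ is then klt, $K_W=K_X|_W$ and $\Ric(\omega|_W)=\alpha|_W$.
\end{itemize}

Fix a projective resolution $\pi:\widehat X\to X$ that is an isomorphism over $X_\reg$, such that the preimage of the singular locus is a normal crossing divisor $D$. Fix a K\"ahler form $\widehat\omega$ on $\widehat X$. Put $\rho=-\log|s_D|^2$, where the canonical section $s_D$ of $\mathcal O(D)$ is measured with a smooth metric chosen so that $\rho\geq1$. Then $\rho$ is an exhaustion function of $X_\reg$, and
\begin{equation}\label{tsuji}
e^{-C\rho}\,\widehat\omega\leq\omega\leq e^{C\rho}\,\widehat\omega\qquad\text{on }X_\reg.
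\end{equation}
The upper bound is the standard second-order estimate (Tsuji's trick) by which the smoothness of $\omega$ is established. The proof of \cite[Thm.~B.1]{BBEGZ19} gives $\tr_{\widehat\omega}\omega\leq Ce^{-\psi}$, where $\psi$ has logarithmic poles along $D$. The lower bound follows because $\omega^n\geq e^{-C\rho}\widehat\omega^n$. In particular, an algebraic tensor on $X_\reg$ has $\omega$-norm at most $e^{C\rho}$.

Let $\Delta=\tr_\omega\ddc$. Integrals over $X_\reg$ are taken against $\omega^n$.

\begin{lemm}\label{liouville}
There are functions $\chi_t\in\mathcal C^\infty_c(X_\reg,[0,1])$, increasing to $1$ as $t\to\infty$, such that $\int\rho\,|\Delta\chi_t|\to0$. Consequently, if $0\leq I\leq C\rho$ and $\Delta I\geq0$ as a distribution on $X_\reg$, then $\Delta I=0$.
\end{lemm}

\begin{proof}
The form $\ddc\rho$ extends smoothly to $\widehat X$ and represents a multiple of $c_1(D)$. Since $\pi^*\omega$ has bounded potentials, $(\pi^*\omega)^{n-1}$ has finite mass and does not charge $D$. Hence $\Delta\rho$ is integrable, and $\int\Delta\rho$ is a multiple of $D\cdot[\pi^*\omega]^{n-1}$. This number is zero because $D$ is exceptional.

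Let $\phi'$ be the continuous function equal to $1$ on $(-\infty,t]$, affine on $[t,2t]$ and zero on $[2t,\infty)$, and let $\phi$ be a primitive. As $\phi(\rho)$ is constant outside a compact set, $\int\Delta\phi(\rho)=0$. This reads
\[
\frac1t\int_{t<\rho<2t}|\partial\rho|^2=\int\phi'(\rho)\Delta\rho=\int(\phi'(\rho)-1)\Delta\rho\leq\int_{\rho>t}|\Delta\rho|.
\]
Put $\chi_t=\chi(\rho/t)$, where $\chi$ is smooth and non-increasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then
\[
\int\rho\,|\Delta\chi_t|\leq C\int_{t<\rho<2t}\Big(|\Delta\rho|+\frac{|\partial\rho|^2}{t}\Big)\leq C\int_{\rho>t}|\Delta\rho|\longrightarrow0.
\]
Finally, the total mass of the positive measure $\Delta I$ is $\lim_t\int I\,\Delta\chi_t=0$.
\end{proof}

\subsection{Bochner principle for plurisubharmonic functions}
Let $E$ be a Hermitian holomorphic vector bundle on $X_\reg$, with its Chern connection. Around a point $x$, choose coordinates $z$ that are orthonormal at $x$ and a \emph{normal frame} of $E$. In such a frame the squared norm of $v$ is $\langle h(z)v,v\rangle$, with
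\begin{equation}\label{normal}
h(z)=\mathrm{Id}-\sum_{\mu,\nu}\Theta_{\mu\bar\nu}\,z_\mu\bar z_\nu+O(|z|^3).
\end{equation}
The $\Theta_{\mu\bar\nu}$ are the curvature endomorphisms at $x$, and $\kappa=\sum_\mu\Theta_{\mu\bar\mu}$ is the \emph{mean curvature}. For $E=T$ it is the Ricci endomorphism. So $\kappa\geq0$ on every parallel subbundle of $\bigwedge^pT$ when $\alpha\geq0$, and on $\Omega$ when $\alpha\leq0$. We take all paths to be concatenations of smooth embedded arcs, which does not affect holonomy groups.

\begin{prop}\label{bochner}
Assume $\kappa\geq0$. Let $u$ be a psh function on the total space of $E$ such that, for every $R>0$, we have $u\leq C_R\,\rho$ on $\{|v|\leq R\}$. Then $u$ is invariant under parallel transport.
\end{prop}

\begin{proof}
Fix $R$, and let $B_x$ be the ball of radius $R$ in $E_x$, with the Lebesgue measure $dv$ given by the metric. For a function $w$ on $E$, put $I_w(x)=\int_{B_x}w\,dv$.

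\step{Step 1: The Laplacian of an average}
Let $w$ be smooth and psh over a neighbourhood of $x$. In a normal frame,
\[
I_w(z)=\int_{|v|\leq R}w\big(z,h(z)^{-1/2}v\big)\,dv,\qquad h^{-1/2}=\mathrm{Id}+\tfrac12\sum\Theta_{\mu\bar\nu}z_\mu\bar z_\nu+O(|z|^3).
\]
Writing $\nabla$ for the real gradient in $E_x$, we get
\[
\Delta I_w(x)=\int_{B_x}\sum_\mu\frac{\partial^2w}{\partial z_\mu\partial\bar z_\mu}\,dv+\frac12\int_{B_x}\langle\nabla w,\kappa v\rangle_\R\,dv.
\]
The last integral is non-negative. Indeed, let $\kappa_j\geq0$ be the eigenvalues of $\kappa$, and $v_j$ the coordinates in a unitary eigenbasis. On each sphere the divergence theorem gives
\[
\int_{|v|=s}\langle\kappa\nabla w,v\rangle_\R=s\int_{|v|\leq s}\operatorname{div}(\kappa\nabla w)=4s\int_{|v|\leq s}\sum_j\kappa_j\frac{\partial^2w}{\partial v_j\partial\bar v_j}\geq0.
\]

Now let $f(t)=\log(1+e^t)$ and $g=f'$. Then $g$ is bounded and strictly increasing on $[-\infty,\infty)$, and $(g')^2\leq f''$. Since $dh(0)=0$, the vectors $\partial/\partial z_\mu$ are horizontal along $E_x$. Write $\partial^{\mathrm{hor}}$ for the horizontal part of $\partial$. Taking $w=f(\varphi)$ with $\varphi$ smooth and psh, we obtain
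\begin{equation}\label{key}
\Delta I_{f(\varphi)}(x)\geq\int_{B_x}f''(\varphi)\,|\partial^{\mathrm{hor}}\varphi|^2\,dv\geq\int_{B_x}|\partial^{\mathrm{hor}}g(\varphi)|^2\,dv.
\end{equation}

\step{Step 2: Conclusion}
We may assume $u\not\equiv-\infty$. Over a small ball of $X_\reg$, convolution in a trivialization gives smooth psh functions $u_\delta$ decreasing to $u$. For a test function $\chi\geq0$ on that ball, \eqref{key} yields
\[
0\leq\int\chi(x)\int_{B_x}|\partial^{\mathrm{hor}}g(u_\delta)|^2\,dv\leq\int I_{f(u_\delta)}\,\Delta\chi\ \xrightarrow[\delta\to0]{}\ \int I_{f(u)}\,\Delta\chi.
\]
Hence $\Delta I_{f(u)}\geq0$ on $X_\reg$. As $0\leq I_{f(u)}\leq C\rho$, Lemma~\ref{liouville} shows that $\Delta I_{f(u)}=0$. So the limit above is zero, and $\partial^{\mathrm{hor}}g(u_\delta)\to0$ in $L^2_{\mathrm{loc}}$ on $\{|v|<R\}$.

Since $R$ is arbitrary, the real function $g(u)$ is annihilated, as a distribution, by the horizontal lift of every compactly supported vector field on $X_\reg$. Thus the flow of such a lift preserves $u$ almost everywhere. It then preserves $u$ everywhere, because a psh function equals its essential upper limit at each point. These flows realize the parallel transport along any embedded arc.
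\end{proof}

\begin{coro}\label{parallel}
If $\alpha\geq0$, the holomorphic sections of $\Sym^m\Omega$ and of $\bigwedge^p\Omega$ are parallel. If $\alpha\leq0$, so are those of $\Sym^mT$.
\end{coro}

\begin{proof}
View the section $\sigma$ as a holomorphic function on $E=T$, $\bigwedge^pT$ or $\Omega$ respectively. By \eqref{tsuji}, Proposition~\ref{bochner} applies to $\log|\sigma-c|$ for every $c\in\C$. Hence $\sigma$ is invariant under parallel transport.
\end{proof}

\subsection{A vanishing theorem}
Let $E\subset\bigwedge^pT$ be a parallel subbundle. The orthogonal projection onto $E$ is holomorphic, so $E$ extends to a direct summand $\mathcal E$ of $(\bigwedge^p\mathcal T_X)^{**}$. We say that $E^*$ is \emph{pseudo-effective} if for every $c>0$ there are integers $l\geq1$ and $m>cl$ with $H^0(X_\reg,\Sym^mE^*\otimes H^l)\neq0$.

Fix $x\in X_\reg$, and let $\hol$ be the holonomy algebra at $x$. We consider the following condition:
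\begin{equation}\label{star}\tag{$\star$}
\text{for every }v\in E_x\text{ there is }A\in\hol\text{ with }Av=iv.
\end{equation}

\begin{prop}\label{vanishing}
If $\alpha\geq0$ and $E$ satisfies \eqref{star}, then $E^*$ is not pseudo-effective.
\end{prop}

\begin{proof}
Suppose that there are non-zero sections $\sigma_j$ of $\Sym^{m_j}E^*\otimes H^{l_j}$ with $l_j/m_j\to0$.

\step{Step 1: A psh function on $E$}
Give $H$ a smooth metric with curvature $\theta_H$. The functions $u_j(v)=m_j^{-1}\log|\sigma_j(v)|^2$ on $E$ satisfy
\[
\ddc u_j\geq-(l_j/m_j)\,\theta_H,\qquad u_j(tv)=u_j(v)+\log|t|^2\quad(t\in\C^*).
\]
Choose a surjection $\Phi:(H^{-b})^{\oplus N}\to\mathcal E$. By normality, $\sigma_j\circ\Phi$ extends to a section of $H^{l_j+bm_j}\boxtimes\mathcal O(m_j)$ on $X\times\mathbb P^{N-1}$. So $\varphi_j(w)=u_j(\Phi(w))-\log|w|^2$ defines a function on the compact manifold $\widehat X\times\mathbb P^{N-1}$, and $\ddc\varphi_j$ is bounded below independently of $j$. Rescale $\sigma_j$ so that $\max\varphi_j=0$. By the usual compactness of quasi-psh functions, $(\varphi_j)$ is bounded in $L^1$.

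Let $|\cdot|_\Phi$ be the quotient norm on $E$. Then $u_j\leq\log|\cdot|_\Phi^2$, and no subsequence of $(u_j)$ tends to $-\infty$ locally uniformly. Hence a subsequence converges in $L^1_{\mathrm{loc}}(E)$ to a psh function $u\not\equiv-\infty$ with
\[
u(tv)=u(v)+\log|t|^2,\qquad u(v)\leq\log|v|_\Phi^2.
\]
On $\widehat X$, the map $\Phi$ is a meromorphic bundle map to $\bigwedge^pT_{\widehat X}$, and it is holomorphic of constant rank outside $D$. By the Nullstellensatz applied to its minors, its non-zero singular values are at least $e^{-C\rho}$. Together with \eqref{tsuji}, this gives $|v|_\Phi\leq e^{C\rho}|v|$. By Proposition~\ref{bochner}, $u$ is invariant under parallel transport.

\step{Step 2: The curvature at a maximum}
Let $v$ maximize $u$ on the unit sphere of $E_x$, and put $M=u(v)$. Invariance and homogeneity give $u\leq M+\log|\cdot|^2$ on all of $E$. In particular $M$ is finite.

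Let $v'\in E_y$ be any parallel transport of $v$, so that $u(v')=M$. Let $s(z)$ be the constant section $v'$ in a normal frame at $y$. By \eqref{normal},
\[
u(s(z))-M\leq\log|s(z)|^2=-\sum\langle\Theta_{\mu\bar\nu}v',v'\rangle z_\mu\bar z_\nu+O(|z|^3).
\]
The left side is psh and vanishes at $z=0$. Averaging over small circles in each complex line shows that the Hermitian matrix $(\langle\Theta_{\mu\bar\nu}v',v'\rangle)$ is seminegative. Its trace is $\langle\kappa v',v'\rangle\geq0$, so the matrix is zero.

By the Ambrose--Singer theorem, the image of $\hol$ in $\mathrm{End}(E_x)$ is spanned by the parallel transports to $x$ of the curvature endomorphisms of $E$. Therefore $\langle Av,v\rangle=0$ for all $A\in\hol$, which contradicts \eqref{star}.
\end{proof}

\section{Holonomy decomposition}

Let $\Hol(X)$ be the holonomy group of $(X_\reg,\omega)$ at $x$, and $\Hol^\circ(X)$ the restricted holonomy group. We use the theorems of de Rham, Borel--Lichnerowicz and Berger--Simons in the following form, which does not require completeness; see \cite[Ch.~IV, \S5]{KN63}, \cite{Sim62} and \cite[Ch.~10]{Bes87}.

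\begin{theo}\label{berger}
For a connected K\"ahler manifold there are decompositions
\[
T_x=V_0\oplus V_1\oplus\dots\oplus V_r,\qquad\Hol^\circ=G_1\times\dots\times G_r,
\]
where the $V_j$ are orthogonal complex subspaces. The compact connected group $G_j$ acts irreducibly and non-trivially on $V_j$, and trivially on the other summands. Either $G_j$ contains the scalars $\U(1)\subset\U(V_j)$, or $\dim V_j\geq2$ and $G_j$ is $\SU(V_j)$ or $\Sp(V_j)$.
\end{theo}

The first alternative covers $\U(V_j)$ and the Hermitian symmetric cases. We have $k=\dim V_0$. The group $\Hol(X)$ normalizes $\Hol^\circ(X)$. So it preserves $V_0$, and it permutes the pairwise non-isomorphic representations $V_1,\dots,V_r$. Let $F_0\subset T$ be the flat parallel subbundle defined by $V_0$.

In both alternatives, the $G_j$-orbit of a vector $v\in V_j$ contains the circle $\U(1)v$, because $\SU$ and $\Sp$ are transitive on spheres. Working one factor at a time, we conclude that
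\begin{equation}\label{rotate}
F_0^\perp\text{ satisfies \eqref{star}.}
\end{equation}

Removing an analytic subset of codimension at least two from a manifold does not change its fundamental group. By the Ambrose--Singer theorem and continuity, it does not change the holonomy algebra either. Hence a cover $X'\to X$ has the same restricted holonomy as $X$, and $\Hol(X')$ has finite index in $\Hol(X)$. Conversely, every finite-index subgroup of $\Hol(X)$ arises in this way, since $\pi_1(X_\reg)$ surjects onto $\Hol(X)/\Hol^\circ(X)$.

\begin{proof}[Proof of Theorem~\ref{A}]
Let $\alpha\geq0$. A holomorphic section of $\Sym^m\Omega$ is parallel by Corollary~\ref{parallel}. It is thus determined by its value at $x$, which is a $\Hol^\circ(X)$-invariant polynomial $P$ on $T_x$. Let $v_0\in V_0$ and $v\in V_0^\perp$. By \eqref{rotate}, $P(v_0+tv)$ is constant on the circle $|t|=1$, hence for all $t\in\C$. So $P\in\Sym^mV_0^*$, a space of dimension $\binom{m+k-1}{m}$. When $\alpha\leq0$, argue in the same way with the dual representation, which is the complex conjugate of $T_x$.
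\end{proof}

\emph{From now on we assume $\alpha\geq0$.} The algebraicity criterion \cite[Prop.~8.4]{Dru18} states that a foliation on a normal projective variety has algebraic leaves if its dual is not pseudo-effective in the above sense. Parallel subbundles of $T$ are involutive, so Proposition~\ref{vanishing} and \eqref{rotate} give the following.

\begin{coro}\label{algebraic}
Every parallel subbundle of $F_0^\perp$ is a foliation with algebraic leaves.
\end{coro}

\section{Analysis of the bound}

\begin{prop}\label{flat}
There are a projective klt variety $W$ and a lattice $\Lambda\subset\C^k$ acting on $W$ such that the diagonal quotient $X_1=(\C^k\times W)/\Lambda$ is a cover of $X$. The pullback of $\omega$ to $\C^k\times W$ is the product of the Euclidean metric and an admissible metric with restricted holonomy $G_1\times\dots\times G_r$ on $V_0^\perp$.
\end{prop}

\begin{proof}
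By \cite[Thm.~1.5 and \S8.1]{GKP16}, after replacing $X$ by a cover, every finite-dimensional complex representation of $\pi_1(X_\reg)$ factors through $\pi_1(X)$.

\step{Step 1: Integrating the flat factor}
On the universal cover of $X_\reg$, take a parallel unitary frame $\xi_1,\dots,\xi_k$ of $F_0$. The dual $1$-forms vanishing on $F_0^\perp$ are parallel, hence closed. They integrate to a holomorphic map $z$ to $\C^k$, equivariant for a representation
\[
\pi_1(X_\reg)\longrightarrow\C^k\rtimes\U(k)\subset\GL_{k+1}(\C).
\]
Let $\Gamma$ be its image. The representation factors through $\pi_1(X)$, so it defines a connected unramified Galois covering $\widetilde X\to X$ with group $\Gamma$. The map $z$ and the fields $\xi_j$ descend to $\widetilde X_\reg$, and they extend to $\widetilde X$ by normality.

Holomorphic vector fields on complex spaces have local flows \cite{Kau65}. The family $\{\sum a_j\xi_j:|a|\leq1\}$ is compact and $\Gamma$-invariant, and $\widetilde X/\Gamma$ is compact. So these flows exist for a uniform time, and hence for all times. The $\xi_j$ are parallel, so they commute and their flows are isometries of $\widetilde X_\reg$. We obtain an action of $\C^k$ with $z(a\cdot y)=z(y)+a$. It gives a holomorphic and isometric splitting
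\[
\widetilde X\simeq\C^k\times W,\qquad W=z^{-1}(0),
\]
with $W$ connected and normal. The group $\Gamma$ preserves both foliations, so it acts diagonally.

\step{Step 2: The group $\Gamma$ is crystallographic}
The leaves of $F_0^\perp$ are the images of the sets $\{a\}\times W_\reg$. By Corollary~\ref{algebraic}, we can choose $a$ so that this leaf has a Zariski closure of dimension $n-k$. The preimage of this closure in $\widetilde X$ is a closed analytic subset of dimension $n-k$. Each $\{\gamma a\}\times W$, for $\gamma\in\Gamma$, is one of its irreducible components. Irreducible components form a locally finite family, so the orbit $\Gamma a$ is discrete.

Since $X$ is compact, $\Gamma$ acts cocompactly on $\C^k$. Hence $\Gamma a$ contains $2k+1$ points that are affinely independent over $\R$. An element of $\Gamma$ close to the identity fixes these points, and is therefore trivial. So $\Gamma$ is a discrete cocompact group of Euclidean isometries. By Bieberbach's theorem, its translations form a lattice $\Lambda$ of finite index.

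Then $X_1=\widetilde X/\Lambda$ is finite and \'etale over $X$, and $W$ is a fibre of $X_1\to\C^k/\Lambda$. In particular $W$ is projective. The remaining assertions follow from the splitting and Section~\ref{setup}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Theorem~\ref{A} with $m=1$, applied to all covers of $X$, gives $\widetilde q(X)\leq k$. The forms $dz_1,\dots,dz_k$ on $X_1$ give the reverse inequality.
\end{proof}

\begin{rema}\label{albanese}
Let $X'$ be a cover of $X$, and let $X'\to A$ be a surjection with connected fibres onto a $k$-dimensional torus. Then this is the Albanese map. Indeed, $\dim\Alb(X')\leq k$, so the induced map $\Alb(X')\to A$ is an isogeny and $X'\to\Alb(X')$ is onto. The isogeny has degree one because the fibres are connected.
\end{rema}

\section{Irreducible pieces}

\begin{defi}\label{pieces}
Let $W$ be a normal projective variety of dimension $d$. It is \emph{hereditarily rationally connected} (HRC) if all its covers are rationally connected.

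Suppose that $d\geq2$, that $K_W\sim0$ and that $W$ has canonical singularities. Then $W$ is \emph{irreducible Calabi--Yau} (ICY) if, on every cover, the algebra of reflexive forms is generated by a form of degree $d$. It is \emph{irreducible holomorphic symplectic} (IHS) if, on every cover, this algebra is generated by the pullback of a fixed symplectic form on $W_\reg$.
\end{defi}

We will use an elementary fact twice. Let $G\subset\U(V)$ be compact, connected and irreducible. By Schur's lemma its centralizer is $\U(1)$, so
\begin{equation}\label{normalizer}
\text{the normalizer of $G$ in $\U(V)$ has identity component }\U(1)\cdot G.
\end{equation}

\begin{prop}\label{irreducible}
Let $W$ be a projective klt variety of dimension $d$, with an admissible metric of semipositive Ricci curvature and restricted holonomy $G$.
\begin{enumerate}
\item[(i)] If $G$ contains the scalars $\U(1)$, then $W$ is HRC.
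\item[(ii)] If $d\geq2$ and $G=\SU(d)$ (resp.\ $\Sp(d/2)$), then some cover of $W$ has holonomy $G$ and is ICY (resp.\ IHS).
\end{enumerate}
\end{prop}

\begin{proof}
(i) The hypothesis passes to covers, so it is enough to show that $W$ is rationally connected. Suppose it is not. The maximal rationally connected fibration of a resolution gives a dominant map $\psi:W\dashrightarrow Y$ to a projective manifold of dimension $p\geq1$. By \cite{GHS03}, $Y$ is not uniruled, so $K_Y$ is pseudo-effective by \cite{BDPP13}.

Let $L$ be ample on $Y$, and choose $b\geq1$ such that $H^b\otimes\psi^*L^{-1}$ has a non-zero section on $W_\reg$. For every integer $c>0$ the divisor $cK_Y+L$ is big, so some multiple $l(cK_Y+L)$ has a non-zero section. The map $\psi$ is defined in codimension one. Pulling back therefore gives a non-zero section of $\Sym^{lc}(\bigwedge^p\Omega)\otimes H^{lb}$ on $W_\reg$. Thus $\bigwedge^p\Omega$ is pseudo-effective. But $\U(1)$ acts on $\bigwedge^pT$ with weight $p$, so $\bigwedge^pT$ satisfies \eqref{star}. This contradicts Proposition~\ref{vanishing}.

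(ii) The metric is Ricci-flat, so $\alpha$ pulls back to zero on a resolution $\widehat W$, and $K_W\equiv0$. By Theorem~\ref{A}, $\widehat W$ has no non-zero holomorphic $1$-form. Hence numerically trivial line bundles on $\widehat W$ are torsion, and so is $K_W$. Passing to the index-one cover, we may assume $K_W\sim0$. The klt singularities of $W$ are then canonical.

The holomorphic volume form is parallel by Corollary~\ref{parallel}, so $\Hol(W)$ lies in the normalizer of $G$ in $\SU(d)$. By \eqref{normalizer}, $G$ has finite index in this group. After a further cover we have $\Hol(W)=G$, and every cover of $W$ then has holonomy $G$ too. By Corollary~\ref{parallel}, the reflexive forms on such a cover correspond exactly to the $G$-invariant elements of $\bigwedge^\bullet T_x^*$. These invariants are generated by the volume form for $\SU(d)$, and by the symplectic form for $\Sp(d/2)$.
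\end{proof}

\section{The structure theorem}

\begin{theo}[precise form of Theorem~\ref{D}]\label{structure}
There is a cover of $X$ of the form
\[
X'=(\C^k\times W')/\Lambda,\qquad W'=W_1\times\dots\times W_r,
\]
with the following properties.
\begin{enumerate}
\item[(i)] The pullback of $\omega$ to $\C^k\times W'$ is the product of the Euclidean metric and admissible metrics on the $W_j$, with restricted holonomy $G_j$.
\item[(ii)] If $G_j\supset\U(1)$, then $W_j$ is HRC. Otherwise $W_j$ is ICY or IHS, and $\Hol(W_j)=G_j$.
\item[(iii)] The lattice $\Lambda\subset\C^k$ acts by $\lambda\cdot(z,w)=(z+\lambda,\exp(\ell(\lambda))w)$, where $\ell$ is an additive map from $\Lambda$ to a commutative Lie algebra of holomorphic vector fields on $W'$.
\item[(iv)] The locally constant fibration $X'\to\C^k/\Lambda$, with fibre $W'$, is the Albanese map.
\end{enumerate}
\end{theo}

\begin{proof}
Start from the cover $X_1=(\C^k\times W)/\Lambda$ of Proposition~\ref{flat}.

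\step{Step 1: Splitting the fibre}
On some cover of $W$, the holonomy group preserves each of $V_1,\dots,V_r$. The tangent sheaf of this cover is then the direct sum of the corresponding parallel foliations. They have algebraic leaves by Corollary~\ref{algebraic}.

We apply the splitting theorem \cite[Thm.~4.14 of the arXiv version]{DGP24}. It states that if the tangent sheaf of a projective klt variety is a direct sum of involutive subsheaves with algebraic leaves, then some cover is a product of normal projective varieties inducing this decomposition. We get a cover $W'=W_1\times\dots\times W_r$ of $W$. The foliations are parallel and orthogonal, so the metric is a product. By Section~\ref{setup}, each $W_j$ is klt and its metric is admissible, with restricted holonomy $G_j$. Replacing each $W_j$ by a cover as in Proposition~\ref{irreducible}, we obtain (i) and (ii).

\step{Step 2: Extending the cover}
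Let $H_1$ be ample on $X_1$, and let $\iota_z:W\to X_1$ be the map $w\mapsto[z,w]$. These maps are all homotopic, and $\iota_\lambda\circ\lambda=\iota_0$ for $\lambda\in\Lambda$. So $\Lambda$ fixes the numerical class of the ample bundle $\iota_0^*H_1$. The automorphisms of $W$ fixing this class form an algebraic group, since their graphs have a fixed Hilbert polynomial.

Let $S$ be the identity component of the Zariski closure of the image of $\Lambda$ in this group. Replacing $\Lambda$ by a subgroup of finite index, we may assume that it maps into $S$. As $S$ is connected and commutative, $\exp:\mathrm{Lie}(S)\to S$ is a surjective homomorphism. As $\Lambda$ is free, the map $\Lambda\to S$ lifts to an additive map $\ell:\Lambda\to\mathrm{Lie}(S)$.

Vector fields on $W$ lift uniquely to $W'$, because $W'$ is normal and $W'\to W$ is \'etale in codimension one. Thus the formula in (iii) defines an action of $\Lambda$ on $\C^k\times W'$ that lifts its action on $\C^k\times W$. The quotient $X'$ is normal, finite over $X_1$ and \'etale over it in codimension one. So $X'$ is projective and is a cover of $X$. Finally, (iv) follows from Remark~\ref{albanese}.
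\end{proof}

\begin{rema}\label{product}
A holomorphic vector field on $W'$ is a sum of vector fields on the factors. An ICY or IHS factor of dimension $d$ has no non-zero vector field, since its tangent sheaf is isomorphic to $\Omega^{[d-1]}$. Hence $\Lambda$ acts on each $W_j$ separately, and trivially on the ICY and IHS factors.

If $\alpha=0$, then $G_j\subset\SU(V_j)$ for all $j$, so there are no other factors. In that case $X'=\C^k/\Lambda\times W'$, which is the singular Beauville--Bogomolov decomposition.
\end{rema}

\section{Compactness of the holonomy}

\begin{proof}[Proof of Theorem~\ref{C}]
Take $X'$ as in Theorem~\ref{structure}. By Remark~\ref{product}, $\Hol(X')$ preserves each $V_j$. It acts trivially on $V_0$, because $\Lambda$ acts on $\C^k$ by translations. If $W_j$ is ICY or IHS, it acts on $V_j$ through $\Hol(W_j)=G_j$, because $\Lambda$ acts trivially on $W_j$. For the other $j$, it acts through the normalizer of $G_j$ in $\U(V_j)$. Here $G_j\supset\U(1)$, so by \eqref{normalizer} this normalizer contains $G_j$ with finite index.

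Therefore the compact group $\prod_jG_j$ has finite index in $\Hol(X')$, and hence in $\Hol(X)$.
\end{proof}

\section{Fundamental groups}

We use two finiteness theorems for a normal projective variety $W$.
\begin{itemize}
\item If $W$ is klt, $K_W\equiv0$ and $\widetilde q(W)=0$, then $\pi_1(W_\reg)$ is finite \cite[Thm.~1.3]{FGSW26}.
\item If every non-zero torsion-free quotient of $\mathcal T_W$ has positive degree with respect to an ample class, then $\pi_1(W_\reg)$ is finite \cite[Thms.~1.6 and~1.7]{JLR25}.
\end{itemize}

\begin{lemm}\label{slope}
Let $W$ be a projective klt variety with an admissible metric $\omega\in c_1(H)$ of semipositive Ricci curvature. Assume that its restricted holonomy is irreducible and contains $\U(1)$. Then every non-zero torsion-free quotient $\mathcal Q$ of $\mathcal T_W$ has positive $H$-degree.
\end{lemm}

\begin{proof}
Let $p$ be the rank of $\mathcal Q$. Extend $(\det\mathcal Q)^*$ from $W_\reg$ to a line bundle $L$ on $\widehat W$, and give $L$ a smooth metric with curvature $\beta$. As in Lemma~\ref{liouville}, $\tr_\omega\beta$ is integrable, and $\int\tr_\omega\beta=-c\deg\mathcal Q$ for some $c>0$.

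The quotient map defines an algebraic section $\sigma$ of $\bigwedge^p\Omega\otimes L^{-1}$, which is non-zero where $\mathcal Q$ is locally free. Let $\kappa\geq0$ be the endomorphism of $\bigwedge^p\Omega$ induced by $\Ric\omega$, and let $\nabla^\perp\sigma$ be the component of $\nabla\sigma$ orthogonal to $\sigma$. For $\varepsilon>0$, Bochner's formula gives
\[
\Delta\log(\varepsilon+|\sigma|^2)\geq\frac{|\sigma|^2}{\varepsilon+|\sigma|^2}\,(\tr_\omega\beta+P),\qquad P=\frac{|\nabla^\perp\sigma|^2+\langle\kappa\sigma,\sigma\rangle}{|\sigma|^2}\geq0.
\]
Integrate against $\chi_t$. By \eqref{tsuji} and Lemma~\ref{liouville}, the left side tends to zero as $t\to\infty$. Letting $\varepsilon\to0$ then gives $\int P\leq c\deg\mathcal Q$.

If $\deg\mathcal Q\leq0$, then $P=0$. So $\mathcal Q^*\subset\Omega$ is parallel outside a set of codimension two, and $p=\dim W$ by irreducibility. Now $\langle\kappa\sigma,\sigma\rangle=0$ says that the scalar curvature vanishes, whence $\Ric\omega=0$. This is impossible when the restricted holonomy contains $\U(1)$.
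\end{proof}

\begin{proof}[Proof of Theorem~\ref{E}]
Choose $\omega\in c_1(H)$, and take $X'$ as in Theorem~\ref{structure}. Extend $\ell$ to an $\R$-linear map on $\C^k$. The map $(z,w)\mapsto(z,\exp(-\ell(z))w)$ induces a diffeomorphism $X'_\reg\simeq\C^k/\Lambda\times W'_\reg$. Hence
\[
\pi_1(X'_\reg)\simeq\Z^{2k}\times\prod_j\pi_1(W_{j,\reg}).
\]
Each $\pi_1(W_{j,\reg})$ is finite. This follows from the first result above if $W_j$ is ICY or IHS, and from the second one and Lemma~\ref{slope} otherwise. So $\pi_1(X_\reg)$ contains $\Z^{2k}$ as a subgroup of finite index.
\end{proof}

\begin{thebibliography}{BBEGZ19}
\footnotesize

\bibitem[BBEGZ19]{BBEGZ19} R.~Berman, S.~Boucksom, P.~Eyssidieux, V.~Guedj, A.~Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem[BDPP13]{BDPP13} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

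\bibitem[Bes87]{Bes87} A.~Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[CCP19]{CCP19} F.~Campana, J.~Cao, M.~P\u{a}un, \emph{Subharmonicity of direct images and applications}, arXiv:1906.11317.

\bibitem[CDP14]{CDP14} F.~Campana, J.-P.~Demailly, T.~Peternell, \emph{Rationally connected manifolds and semipositivity of the Ricci curvature}, in Recent advances in algebraic geometry, London Math. Soc. Lecture Note Ser. 417.

\bibitem[CG71]{CG71} J.~Cheeger, D.~Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971).

\bibitem[CGGN22]{CGGN22} B.~Claudon, P.~Graf, H.~Guenancia, P.~Naumann, \emph{K\"ahler spaces with zero first Chern class: Bochner principle, Albanese map and fundamental groups}, J. Reine Angew. Math. 786 (2022).

\bibitem[Dai26]{Dai26} L.~Dailly, \emph{Klt varieties with semipositive anticanonical bundle: symmetric tensors, holonomy and structure}, arXiv:2610.37002.

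\bibitem[DGP24]{DGP24} S.~Druel, H.~Guenancia, M.~P\u{a}un, \emph{A decomposition theorem for $\mathbb Q$-Fano K\"ahler--Einstein varieties}, C. R. Math. 362 (2024), arXiv:2008.05352.

\bibitem[Dru18]{Dru18} S.~Druel, \emph{A decomposition theorem for singular spaces with trivial canonical class of dimension at most five}, Invent. Math. 211 (2018).

\bibitem[EGZ09]{EGZ09} P.~Eyssidieux, V.~Guedj, A.~Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. 22 (2009).

\bibitem[FGSW26]{FGSW26} X.~Fu, B.~Guo, J.~Song, J.~Wang, \emph{Fundamental groups of Calabi--Yau spaces}, arXiv:2610.09269.

\bibitem[GGK19]{GGK19} D.~Greb, H.~Guenancia, S.~Kebekus, \emph{Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups}, Geom. Topol. 23 (2019).

\bibitem[GHS03]{GHS03} T.~Graber, J.~Harris, J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).

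\bibitem[GKP16]{GKP16} D.~Greb, S.~Kebekus, T.~Peternell, \emph{\'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties}, Duke Math. J. 165 (2016).

\bibitem[HP19]{HP19} A.~H\"oring, T.~Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. 216 (2019).

\bibitem[JLR25]{JLR25} E.~Jovinelly, B.~Lehmann, E.~Riedl, \emph{Free curves and fundamental groups}, with an appendix by A.~J. de Jong, arXiv:2510.27031.

\bibitem[Kau65]{Kau65} W.~Kaup, \emph{Infinitesimale Transformationsgruppen komplexer R\"aume}, Math. Ann. 160 (1965).

\bibitem[KN63]{KN63} S.~Kobayashi, K.~Nomizu, \emph{Foundations of differential geometry I}, Interscience, 1963.

\bibitem[Kob80]{Kob80} S.~Kobayashi, \emph{The first Chern class and holomorphic symmetric tensor fields}, J. Math. Soc. Japan 32 (1980).

\bibitem[MW21]{MW21} S.~Matsumura, J.~Wang, \emph{Structure theorem for projective klt pairs with nef anti-canonical divisor}, arXiv:2105.14308.

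\bibitem[Sim62]{Sim62} J.~Simons, \emph{On the transitivity of holonomy systems}, Ann. of Math. 76 (1962).

\end{thebibliography}

\end{document}
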